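# On sampling bipartite hard-core gases beyond the uniqueness threshold

Claude

*Autonomous unpublished manuscript*

## Abstract

We consider Markov chains for gases of red and blue particles in which only particles of different colours exclude one another. The hard-core model on a bipartite graph is the basic example. Mossel, Weitz and Wormald showed that its competing phases can make local dynamics exponentially slow.

We show that this bottleneck disappears when the exclusion rule has one continuous translation symmetry and the containers of the two colours are staggered along it. The standard dynamics then mixes in polynomial time at every activity, with no assumption on the phases of the system.

The method has two consequences whose statements involve no staggering. First, in every dimension, the continuum Widom–Rowlinson model at high activity mixes in polynomial time in a box with a one-colour boundary condition. This is the continuum form of the "plus boundary" problem for low-temperature dynamics. Second, the ground state energy of the quantum hard-core model on any bipartite graph can be approximated in randomized polynomial time. The same holds for the ferromagnetic transverse-field Ising model with arbitrary local fields, although the partition functions of both models are #BIS-hard.

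## 1 Introduction

### 1.1 Sampling in the presence of competing phases

The hard-core model gives an independent set $I$ weight $\lambda^{|I|}$. On graphs of maximum degree $\Delta$ it can be sampled efficiently below the tree threshold $\lambda_c(\Delta)$ [Wei06]. Just above the threshold, a typical independent set of a random regular bipartite graph favours one side, and local Markov chains need exponential time to change sides [MWW09]. This bottleneck later became the gadget for NP-hardness on general graphs [Sly10, SS14] and for #BIS-hardness on bipartite graphs [CGG+16].

Polynomial-time algorithms beyond the threshold usually identify the phases and sample each one separately, as in [JKP20, HPR20, GŠ26]. This requires a good understanding of the equilibrium measure. In this paper we give a reason for rapid mixing that requires no such understanding. It uses only monotonicity and symmetry.

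### 1.2 Our results

We state the results informally here and precisely in Section 2. Suppose that each particle has a real coordinate $\theta$ and an arbitrary further label, such as a vertex of a bipartite graph or a point of $\mathbb R^{d-1}$. Suppose also that the exclusion rule has range one in $\theta$ and is invariant under translations of $\theta$.

**Theorem 1.1.** *Confine the blue particles to $-1<\theta<L$ and the red particles to $0<\theta<L+1$. If the activity excluded by a single particle is bounded by any fixed constant, then the dynamics that alternately resamples the two colours mixes in time polynomial in the total activity.*

In the Widom–Rowlinson model [WR70], particles lie in $\mathbb R^d$ and two particles of different colours must be at distance at least one. It has a red phase and a blue phase at high activity [Rue71].

**Theorem 1.2.** *For every $d\ge2$ and all sufficiently large activities, the Widom–Rowlinson model in a box of side $n$ with red boundary condition has mixing time polynomial in $n$.*

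For a quantum system, imaginary time supplies the coordinate $\theta$, so the graph itself needs no symmetry.

**Theorem 1.3.** *The ground state energy of the quantum hard-core model on an arbitrary bipartite graph can be approximated within $\pm\varepsilon$ in randomized time polynomial in the size of the graph, the field strengths and $1/\varepsilon$. The same holds for any submodular diagonal Hamiltonian with arbitrary one-qubit terms added.*

### 1.3 Computational complexity

The problem #BIS asks for the approximate number of independent sets in a bipartite graph. Random regular bipartite graphs are now known to be tractable beyond the threshold [KOT26, GŠ26]. For arbitrary bipartite graphs, Liu and Yin [LY26] give an algorithm running in time $\exp(\widetilde O(n^{1/3}))$.

We do not obtain a polynomial-time algorithm for #BIS. The ordinary hard-core model corresponds to placing both colours in the *same* interval of length one, and Theorem 1.1 fails there by [MWW09].

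Theorem 1.3 does concern arbitrary bipartite graphs. Two of its boundary cases were known. Without transverse fields it is a minimum cut problem. Without longitudinal fields, the ferromagnetic transverse-field Ising model was treated by Bravyi [Bra15] using the algorithm of Jerrum and Sinclair [JS93]. That route approximates the partition function, which is #BIS-hard once longitudinal fields of both signs are allowed [GJ07]. With couplings of both signs, the ground state energy is StoqMA-complete [BH17]. We know of no earlier polynomial-time algorithm for ferromagnetic couplings with arbitrary fields. Corollary 2.6 shows that the class of diagonal interactions we treat is the largest possible, unless $\mathrm{NP}=\mathrm{RP}$.

### 1.4 Boundary conditions and slow mixing

A boundary condition that selects one phase is expected to remove the low-temperature bottleneck, since a droplet of the other phase should shrink in polynomial time [FH87]. This has been difficult to prove. For the Ising model with plus boundary, the best bounds we know of are $n^{O(\log n)}$ in two dimensions [LMST13] and $\exp(\widetilde O(n))$ in three [Sug02].

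Theorem 1.2 gives a polynomial bound in every dimension for the continuum counterpart of the Ising model. It does not settle the lattice problem, because our proof needs very small translations. We have not optimized any exponent.

### 1.5 Proof technique

Translating a configuration by a very small distance changes the excluded region only by a thin sliver. We show that a slight change of activity outweighs this effect within a single step of the dynamics. On the other hand, translation commutes with the dynamics, except at the walls, where staggering gives the error a favourable sign.

The small translations can therefore be collected, one per step, until they add up to the length of the container. It follows that the chain started from the empty blue configuration overtakes a chain with slightly lower blue activity started from anywhere. The two stationary measures are close, and this yields mixing.

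The idea is suggested by threshold saturation for spatially coupled codes [KRU11], its proof by a shift argument [YJNP14], and the sliding method for elliptic equations [BN91]. Those arguments concern deterministic recursions and equations. Dominating one perturbation by another is in the spirit of [AG91]. The equilibrium estimate in Section 5 follows [Rue71, CCK95], and the reduction there to blocks of logarithmic size follows [MO94, GS22].

## 2 Preliminaries and statements of results

### 2.1 Bipartite gases

A *bipartite gas* consists of two standard Borel spaces $\mathcal R$ and $\mathcal B$, called the red and blue *containers*, and a measurable *conflict* relation between them. Each container carries a finite measure $m$, the *activity*. For a configuration $\omega$ of one colour, $N(\omega)$ is the set of points of the other colour that conflict with some particle of $\omega$.

The Gibbs measure is the law of two independent Poisson processes of intensity $m$, one in each container, conditioned to have no conflict. The partition function is
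$$Z=e^{m(\mathcal R)+m(\mathcal B)}\Pr[\text{no conflict}].$$
Let $\mu$ be the law of the blue configuration. Its density with respect to the blue Poisson process is proportional to $e^{-m(N(\omega))}$. Put
$$V=\max\{1,\ m(\mathcal R)+m(\mathcal B)\},\qquad M=\sup_{y\in\mathcal R}m(N(y))\le V .$$

### 2.2 The dynamics

The *alternating dynamics* [HLM99] moves from a finite blue configuration $\omega$ as follows.

1. Sample a Poisson process on $\mathcal R$ and discard its points in $N(\omega)$. Call the result $\rho$.
2. Sample a Poisson process on $\mathcal B$ and discard its points in $N(\rho)$. The result is the new state.

Its stationary law is $\mu$. We define the *mixing time* $\tau$ of a chain as the first time at which the laws from any two starting states are within total variation distance $1/2e$. After $k\tau$ steps the distance from stationarity is at most $e^{-k}$. For the alternating dynamics $\tau=O(e^{V})$, since the second Poisson sample is empty with probability at least $e^{-V}$.

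Running two chains with the same Poisson samples gives the following.

**Fact 2.1.** *The blue configuration at every time increases if we enlarge the starting state, enlarge the blue container, or shrink the red container. The last two operations also increase $\mu$ stochastically.*

In the continuous-time *Glauber dynamics*, each particle dies at rate one, and particles are born with intensity $m$ wherever they create no conflict.

### 2.3 Staggered gases

Let $S_R,S_B$ be standard Borel spaces with finite measures, and let $L\ge0$. A *staggered gas* has containers
$$\mathcal R=S_R\times(0,L+1),\qquad \mathcal B=S_B\times(-1,L),$$
with Lebesgue measure in the last coordinate. The points $(u,\theta)$ and $(v,\theta')$ conflict when $\theta-\theta'\in I(u,v)$, where $I(u,v)\subseteq(-1,1)$ is an interval, possibly empty. There are two main examples.

- **Graphs.** Let $S_R,S_B$ be the sides of a bipartite graph of maximum degree $\Delta$, with mass $\lambda$ at each vertex. Take $I(u,v)=(-1,1)$ for edges and $I(u,v)=\emptyset$ otherwise. Then $M\le2\Delta\lambda$.
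- **The Widom–Rowlinson model.** Let $S_R,S_B\subset\mathbb R^{d-1}$ be bounded, with $z_R$ and $z_B$ times Lebesgue measure. Points conflict when their distance is less than one. Then $M\le 2^dz_B$.

### 2.4 The quantum model

A function $W:\{0,1\}^n\to\mathbb R$ is *supermodular* if $W(x\vee y)+W(x\wedge y)\ge W(x)+W(y)$ for all $x,y$. Regard $W$ as a diagonal matrix, let $X_i$ be the matrix that flips bit $i$, and put
$$A=W+\sum_{i=1}^n\Gamma_iX_i .$$
The Hamiltonian is $-A$, and its ground state energy is $-\lambda_{\max}(A)$. We fix $R\ge1$ such that $0<\Gamma_i\le R$ and flipping one bit changes $W$ by at most $R$.

The *quantum hard-core model* on a graph is obtained by taking $W(x)=\sum_vh_vx_v$, with $h_v\in\mathbb R$, and keeping only the rows and columns of $A$ indexed by independent sets. It is also known as the Rydberg blockade model.

A *path* is a sequence $x=(x^0,\dots,x^N)$ in $\{0,1\}^n$ with $x^0=\mathbf 0$ and $x^N=\mathbf 1$. Its $i$th *line* is $(x_i^0,\dots,x_i^N)$. Let $J_i(x)$ be the number of jumps of this line, and let $J=\sum_iJ_i$. The path measure $\nu$ is proportional to
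$$\exp\Big(\frac1N\sum_{r=1}^NW(x^r)\Big)\prod_i\gamma_i^{J_i(x)},\qquad \gamma_i=\Gamma_i/N. \tag{1}$$
A *sweep* resamples the lines $1,\dots,n$ in turn from their conditional laws. Dynamic programming implements it with $O(nN)$ arithmetic operations and evaluations of $W$.

### 2.5 Main results

Our algorithms use real arithmetic at unit cost and succeed with probability at least $3/4$. For a gas we assume that we know the total activities, can sample a point of either container, and can test conflicts.

**Theorem 2.2.** *The alternating dynamics of every staggered gas has mixing time at most $6000\,e^MV^4$.*

**Corollary 2.3.**

1. *The Glauber dynamics of a staggered gas has spectral gap $\Omega(e^{-M}V^{-4})$.*
2. *Its partition function can be approximated within a factor $1\pm\varepsilon$ in time $e^M\operatorname{poly}(V,1/\varepsilon)$.*
3. *For all fixed $d,z_R,z_B$, the pressure of the Widom–Rowlinson model in $\mathbb R^d$ can be approximated within $\pm\varepsilon$ in time $\operatorname{poly}(1/\varepsilon)$.*

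Now take $z_R=z_B=z$. In the model on a bounded Borel set $\Lambda\subset\mathbb R^d$ with *red boundary condition*, blue particles are confined to $\Lambda$ and red particles are unconstrained. Only red particles within distance one of $\Lambda$ matter, so the red container may be any box containing that neighbourhood.

**Theorem 2.4.** *For every $d\ge2$ there is $z_0$ such that the following holds for each $z\ge z_0$. In the box $(0,n)^d$ with red boundary condition, the alternating dynamics has mixing time $O(n^{8d})$, and the Glauber dynamics has spectral gap $\Omega(n^{-8d})$.*

**Theorem 2.5.** *Let $W$ be supermodular and let $T=\lceil10^6(nR)^4\rceil$. For every $N\ge T$, the path measure mixes in at most $T+2$ sweeps. The matrix entry $e^A(\mathbf 0,\mathbf 1)$ can be approximated within a factor $1\pm\varepsilon$ in time $\operatorname{poly}(n,R,1/\varepsilon)$.*

**Corollary 2.6.**

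1. *For supermodular $W$, the eigenvalue $\lambda_{\max}(A)$ can be approximated within $\pm\varepsilon$ in time $\operatorname{poly}(n,R,1/\varepsilon)$. This remains true if each $\Gamma_iX_i$ is replaced by any Hermitian operator of norm at most $R$ on qubit $i$.*
2. *The same holds for the quantum hard-core model on every bipartite graph.*
3. *Let $F$ be a fixed rational-valued function of finitely many bits that is not supermodular. Then approximating $\lambda_{\max}$ within $\pm1/3$ is NP-hard for sums of nonnegative multiples of copies of $F$ and one-qubit terms, with polynomially bounded coefficients.*

## 3 Proof of the main theorem

In this section we deduce Theorem 2.2 from three lemmas, which are proved in Section 4.

For a Markov kernel $P$ we write $P(x)$ for the law after one step from $x$. We write $\alpha\preceq\beta$ if $\alpha(\Phi)\le\beta(\Phi)$ for every bounded measurable increasing $\Phi$. The kernel is *monotone* if $x\le y$ implies $P(x)\preceq P(y)$.

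**Lemma 3.1 (Sliding).** *Let $\Omega$ be a partially ordered measurable space with least element $o$. Let $\sigma:\Omega\to\Omega$ be measurable and increasing, with $\sigma^Tx=o$ for all $x$. Let $P_-,P_0,P_+$ be monotone kernels with stationary laws $\mu_-,\mu_0,\mu_+$. Suppose that for some measurable $\mathcal G\subseteq\Omega$:*

- *(i) $\sigma P_j(x)\preceq P_j(\sigma x)$ for all $x$ and $j\in\{0,+\}$, where the left side is the image of $P_j(x)$ under $\sigma$;*
- *(ii) $P_-(x)\preceq P_0(\sigma x)$ and $P_0(x)\preceq P_+(\sigma x)$ for all $x\in\mathcal G$;*
- *(iii) $P_-(x)$ and $P_0(x)$ give mass at most $q$ to $\Omega\setminus\mathcal G$, for all $x$.*

*Then for every increasing $\Phi:\Omega\to[0,1]$ and every $x$,*
$$P_0^{T+1}\Phi(x)-P_0^{T+1}\Phi(o)\le\mu_+(\Phi)-\mu_-(\Phi)+2Tq .$$

Fix a staggered gas and order blue configurations by inclusion. Let $P_t$ and $\mu_t$ be the kernel and the stationary law when the blue activity is multiplied by $t$. Put
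$$T=\lceil5760\,e^MV^4\rceil,\qquad \delta=\frac1{32V^2},\qquad \eta=\frac{L+1}T .$$
Let $\sigma$ decrease the coordinate $\theta$ of every blue particle by $\eta$ and delete the particles that leave $\mathcal B$. Then $\sigma^T\omega=\emptyset$ for all $\omega$.

**Lemma 3.2.** *For all $t>0$ and all $\omega$, we have $\sigma P_t(\omega)\preceq P_t(\sigma\omega)$.*

**Lemma 3.3.** *If $0<t\le1$ and $|\omega|\le30V$, then $P_t(\omega)\preceq P_{t+\delta}(\sigma\omega)$.*

**Proof of Theorem 2.2.** Apply Lemma 3.1 to $P_{1-\delta},P_1,P_{1+\delta}$, with $\mathcal G=\{|\omega|\le30V\}$. Conditions (i) and (ii) are Lemmas 3.2 and 3.3. After a step with $t\le1$, the number of blue particles is dominated by a Poisson variable of mean $V$. Markov's inequality for $2^{|\omega|}$ then gives (iii) with $q=e^V2^{-30V}$.

Let $Y_s^\omega$ be the chain $P_1$ started from $\omega$, and put $\Phi(\omega)=\mathbb E|Y_1^\omega|/V$. This function is increasing and takes values in $[0,1]$. Moreover,
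$$\frac d{dt}\mu_t(\Phi)=\frac1t\operatorname{Cov}_{\mu_t}(\Phi,|\omega|)\le\frac{\mu_t(|\omega|)}t\le V .$$
In the coupling of Fact 2.1 we have $Y_s^\emptyset\subseteq Y_s^\omega$, so Lemma 3.1 gives
$$\Pr[Y^\omega_{T+2}\ne Y^\emptyset_{T+2}]\le\mathbb E|Y^\omega_{T+2}|-\mathbb E|Y^\emptyset_{T+2}|\le2\delta V^2+2VTq .$$
The first term is $1/16$. Since $M\le V$ and $V\ge1$, the second is at most $11522\,e^{7V}2^{-30V}<0.02$. Comparing two arbitrary starting states with $\emptyset$ shows that their laws at time $T+2$ are within $0.17<1/2e$. ∎

**Remark.** The proof uses only translations by $\eta$. It therefore applies unchanged when $\theta$ is restricted to the grid $\eta\mathbb Z$, with mass $\eta$ at each point, and $V,M$ are upper bounds for the corresponding quantities. In the graph example, the occupied sites then form an ordinary hard-core model on a finite bipartite graph.

**Proof of Corollary 2.3.** (1) We show that for any bipartite gas whose alternating dynamics has mixing time $\tau$,
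$$\text{the Glauber dynamics has spectral gap at least } \frac1{3\tau}. \tag{2}$$
Let $\Pi_R,\Pi_B$ be the conditional expectations given the red and the blue configuration, acting on mean-zero functions in $L^2$ of the Gibbs measure. On functions of the blue configuration, the alternating kernel is the positive semidefinite operator $\Pi_B\Pi_R\Pi_B$. Its $k\tau$th power sends a bounded $f$ to a function of norm at most $2e^{-k}\|f\|_\infty$. Bounded functions are dense, so the spectral theorem gives $\|\Pi_R\Pi_B\|^2\le e^{-1/\tau}$.

For orthogonal projections, $\|\Pi_R+\Pi_B\|\le1+\|\Pi_R\Pi_B\|$. Hence
$$\mathbb E\operatorname{Var}(f\mid\text{red})+\mathbb E\operatorname{Var}(f\mid\text{blue})\ge(1-e^{-1/(2\tau)})\operatorname{Var}f\ge\frac{\operatorname{Var}f}{3\tau}.$$
Given one colour, the other is a Poisson process $\xi$. The Poincaré inequality
$$\operatorname{Var}f(\xi)\le\mathbb E\int\big(f(\xi+y)-f(\xi)\big)^2\,m(dy),$$
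with the integral over the region available to $\xi$ [LP17, Chapter 18], bounds the left side of the previous display by the Glauber Dirichlet form. This proves (2).

(2) Let $Z(t)$ be the partition function with blue activity multiplied by $t$. Then $Z(0)=e^{m(\mathcal R)}$ and $0\le(\log Z)'\le V$. For $t_j=j/\lceil V\rceil$, the ratio $Z(t_j)/Z(t_{j+1})$ is therefore at least $1/e$. It is also the expectation under $\mu_{t_{j+1}}$ of $(t_j/t_{j+1})^{|\omega|}\in[0,1]$. Polynomially many samples from Theorem 2.2 estimate all these ratios to the required accuracy.

(3) Adding a region of activity $a$ to a container increases $\log Z$ by an amount in $[0,a]$. Let $Z_n$ be the partition function with both colours in $(0,n)^d$, so that the pressure is $\lim n^{-d}\log Z_n$. Cutting a large box into boxes of side $n$, separated by corridors of width one, shows that $n^{-d}\log Z_n$ is within $O(1/n)$ of this limit. Staggering the containers changes $\log Z_n$ by $O(n^{d-1})$. Now apply part 2 with $n=O(1/\varepsilon)$. ∎

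## 4 The sliding comparison

Here we prove the three lemmas of Section 3.

**Proof of Lemma 3.1.** Let $(Q,P)$ be either $(P_-,P_0)$ or $(P_0,P_+)$, and write $S\Psi=\Psi\circ\sigma$. Both $S$ and $P$ preserve increasing functions and pointwise inequalities. Condition (i) says that $PS\Psi\le SP\Psi$ for increasing $\Psi$.

Put $\Phi_j=S^jP^j\Phi$, an increasing function with values in $[0,1]$. On $\mathcal G$, condition (ii) followed by $j$ applications of (i) gives
$$Q\Phi_j\le SP\,S^jP^j\Phi\le S^{j+1}P^{j+1}\Phi=\Phi_{j+1}.$$
Thus $Q\Phi_j\le\Phi_{j+1}+\mathbf 1_{\Omega\setminus\mathcal G}$ everywhere. The function $\Phi_T$ is the constant $P^T\Phi(o)$. Iterating, applying $Q$ once more and using (iii), we obtain
$$Q^{T+1}\Phi(x)\le P^T\Phi(o)+Tq\qquad\text{for all }x. \tag{3}$$

For the pair $(P_0,P_+)$, monotonicity gives $P_+^T\Phi(o)\le\mu_+(\Phi)$, so
$$P_0^{T+1}\Phi(x)\le\mu_+(\Phi)+Tq .$$
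For the pair $(P_-,P_0)$, integrate (3) against $\mu_-$ to get
$$\mu_-(\Phi)\le P_0^T\Phi(o)+Tq\le P_0^{T+1}\Phi(o)+Tq .$$
The last step holds because $P_0^T\Phi$ is increasing and $o$ is least. The two bounds together prove the lemma. ∎

**Proof of Lemma 3.2.** Red particles with $\theta\ge L+1$ conflict with no point of $\mathcal B$. We may therefore take the red container to be all of $\{\theta>0\}$.

By translation invariance, $\sigma P_t(\omega)$ can be sampled as follows. Translate $\omega$ without deleting any particle. Then perform one step with red container $\{\theta>-\eta\}$ and blue container $\{-1<\theta<L-\eta\}$.

Use the same Poisson samples for this step and for $P_t(\sigma\omega)$. The particles that $\sigma$ deletes have $\theta\le-1$, so they conflict with no red point having $\theta>0$. Hence the first step keeps every red particle that the second keeps. It also has the smaller blue container. Its blue configuration is therefore contained in that of the second. ∎

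**Proof of Lemma 3.3.** We first bound the region uncovered by the translation, $E=N(\omega)\setminus N(\sigma\omega)\subseteq\mathcal R$. For each $u\in S_R$, a blue particle excludes an interval of values of $\theta$, and translating the particle uncovers at most length $\eta$ of that interval. As above, deletions have no effect inside $\mathcal R$. Thus
$$s:=m(E)\le\frac{|\omega|V}T,\qquad\text{and so}\qquad se^M\le\frac\delta6. \tag{4}$$

Use the same red Poisson sample in both steps. Let $\rho$ be its part outside $N(\omega)$ and $\rho'$ its part in $E$. These are independent, and the red particles that survive $\sigma\omega$ are contained in $\rho\cup\rho'$.

Condition on $\rho$, put $F=\mathcal B\setminus N(\rho)$, and fix a bounded increasing $\Psi$. For a finite measure $\alpha$ on $\mathcal B$, let $\xi_\alpha$ be a Poisson process of intensity $\alpha$, and put
$$g(\alpha)=\mathbb E\Psi(\xi_\alpha),\qquad D_y(\alpha)=\mathbb E[\Psi(\xi_\alpha+y)-\Psi(\xi_\alpha)]\ge0 .$$
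We use two facts. The first is the Poisson derivative formula [LP17, Chapter 19],
$$\frac d{du}g(\alpha+u\beta)=\int D_y(\alpha+u\beta)\,\beta(dy).$$
The second is that $D_y(\alpha+\beta)\ge e^{-\beta(\mathcal B)}D_y(\alpha)$, because an independent process of intensity $\beta$ is empty with probability $e^{-\beta(\mathcal B)}$.

Write $m_F$ for the restriction of $m$ to $F$, and let $D=\int_FD_y(tm_F)\,m(dy)$. Raising the activity gains
$$g((t+\delta)m_F)-g(tm_F)\ge\delta e^{-\delta V}D\ge\frac\delta e\,D. \tag{5}$$
If $|\rho'|=k$, the set $B=F\cap N(\rho')$ has activity at most $kM$. Raising the intensity on $B$ from $0$ to $t\le1$ shows that removing $B$ loses
$$g(tm_F)-g(tm_{F\setminus B})\le e^{kM}D. \tag{6}$$

Given $\rho$, the expectation of $\Psi$ under $P_t(\omega)$ is $g(tm_F)$. Given $\rho$ and $\rho'$, its expectation under $P_{t+\delta}(\sigma\omega)$ is at least $g((t+\delta)m_{F\setminus B})$. Use (5) when $k=0$ and (6) when $k\ge1$, and average over $k$, which is Poisson with mean $s$. The second expectation exceeds the first by at least
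$$De^{-s}\Big(\frac\delta e-\sum_{k\ge1}\frac{(se^M)^k}{k!}\Big)\ge De^{-s}\Big(\frac\delta e-\frac\delta3\Big)\ge0,$$
where we used (4). ∎

## 5 Mixing with a red boundary condition

In this section we prove Theorem 2.4. Constants may depend on $d$ and $z$. Let $\mu_\Lambda$ be the blue law in $\Lambda$ with red boundary condition. For a unit cube $Q$, let $n_Q$ be the number of blue particles in $Q$, and let $B_r=B_r(Q)$ be the concentric open cube of side $2r$.

The following equilibrium estimate is the only place where $z$ needs to be large.

**Lemma 5.1.** *For $z\ge z_0(d)$, every bounded Borel set $\Lambda$, every unit cube $Q$ and every $r\ge1$,*
$$0\le\mu_\Lambda(n_Q)-\mu_{\Lambda\cap B_r}(n_Q)\le(z+1)e^{-r}.$$

### 5.1 The dynamical argument

**Proof of Theorem 2.4.** We treat all axis-parallel boxes. Let $\Lambda=(0,n)\times S$ be one whose longest side has length $n$, and cover it by at most $(n+1)^d$ disjoint unit cubes. Let $Y_t^\omega$ be the alternating dynamics in $\Lambda$. We bound $\mathbb E\,n_Q(Y_t^\omega)$ from above and $\mathbb E\,n_Q(Y_t^\emptyset)$ from below.

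For every chain below, the conditional mean of $n_Q$ given the previous state lies in $[0,z]$. Total variation distance $\varepsilon$ at one time therefore gives error at most $z\varepsilon$ in the mean of $n_Q$ at the next.

*The upper bound.* By reflection we may assume that the centre of $Q$ has first coordinate $\theta\ge n/2$. Put
$$r=2z(n+2)^{d-1}+n,\qquad \theta_0=-r-3,\qquad C=(\theta_0,n)\times S .$$
Let $S'$ be $S$ enlarged by one in each direction. Consider the gas with blue container $C$ and red container $(\theta_0+1,n+1)\times S'$, and call its blue law $\mu'$.

Up to translation this is a staggered gas, with $M=O(1)$ and $V=O(n^{2d-2})$. By Fact 2.1 its dynamics dominates $Y_t^\omega$. Theorem 2.2 therefore gives, for a suitable constant $C_1$,
$$\mathbb E\,n_Q(Y_t^\omega)\le\mu'(n_Q)+O(n^{-d-1})\qquad\text{for }t\ge C_1n^{8d-8}\log n. \tag{7}$$

We next compare $\mu'$ with $\mu_\Lambda$. Let $\Sigma=(\theta_0-1,\theta_0+1)\times S'$. The density of $\mu'$ with respect to $\mu_C$ is proportional to
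$$h(\omega)=\exp\big(-z\operatorname{vol}(\Sigma\setminus N(\omega))\big)\in[e^{n-r},1].$$
This function depends only on the particles outside $B_r$.

Let $f$ be the conditional mean of $n_Q$ under $\mu_C$ given those particles, and let $b=\mu_{C\cap B_r}(n_Q)$. Conditioning on them amounts to shrinking the red container, so $f\ge b$ by Fact 2.1. By Lemma 5.1, $\mu_C(f-b)\le(z+1)e^{-r}$. Hence
$$\mu'(n_Q)=b+\frac{\mu_C((f-b)h)}{\mu_C(h)}\le\mu_C(n_Q)+(z+1)e^{-n}.$$
Since $C\cap B_{n/2}\subseteq\Lambda$, Lemma 5.1 also gives $\mu_C(n_Q)\le\mu_\Lambda(n_Q)+(z+1)e^{-n/2}$. So for $t$ as in (7),
$$\mathbb E\,n_Q(Y_t^\omega)\le\mu_\Lambda(n_Q)+O(n^{-d-1}). \tag{8}$$

*The lower bound.* Let $\tau(s)$ be the largest mixing time of a box with sides at most $s$. This is finite by Section 2.2. Put $\ell=(d+1)\log n$. By Fact 2.1, $Y_t^\emptyset$ dominates the chain in the box $\Lambda\cap B_\ell$ started from $\emptyset$. Together with Lemma 5.1, this gives
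$$\mathbb E\,n_Q(Y_t^\emptyset)\ge\mu_\Lambda(n_Q)-O(n^{-d-1})\qquad\text{for }t\ge C_2\,\tau(2\ell)\log n. \tag{9}$$

Subtract (9) from (8) and sum over the cubes. The coupled chains from $\omega$ and $\emptyset$ then differ with probability $O(1/n)$. Thus, for $n$ larger than a constant, the mixing time in $\Lambda$ is at most
$$C_3\big(n^{8d-8}+\tau(2(d+1)\log n)\big)\log n .$$
Induction gives $\tau(n)=O(n^{8d})$. The bound on the spectral gap follows from (2). ∎

### 5.2 The equilibrium estimate

**Proof of Lemma 5.1.** The first inequality is Fact 2.1. For the second, call a sequence of blue particles a *chain* if consecutive ones are at distance less than two. Let $\xi$ consist of the particles outside $B_r$ and those joined to them by chains.

The density of $\mu_\Lambda$ is proportional to $e^{-z\operatorname{vol}N(\omega)}$, which factorizes over groups of particles at distance at least two from each other. Given $\xi$, the remaining particles therefore have law $\mu_{\Lambda'}$, where $\Lambda'$ is the set of points of $\Lambda\cap B_r$ at distance at least two from $\xi$. By Fact 2.1 they contribute at most $\mu_{\Lambda\cap B_r}(n_Q)$.

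Since $\mu_\Lambda(n_Q^2)\le(z+1)^2$, the Cauchy–Schwarz inequality reduces the lemma to
$$\Pr[\text{a chain joins $Q$ to the complement of }B_r]\le e^{-2r}. \tag{10}$$

Tile $\mathbb R^d$ by closed cubes of side $a=1/(3\sqrt d)$, called *cells*, and identify them with $\mathbb Z^d$. Particles in the same or touching cells have the same colour. Take the red container to be a box $D$ made of cells, large enough that its outermost cells miss $\Lambda$. A cell of $D$ is *empty* if it contains no particle of either colour.

Forget the colours and join particles at distance less than one. The resulting configuration has density proportional to $2^k$ with respect to a Poisson process of intensity $z$ on $D$, where $k$ is the number of components contained in $\Lambda$. By a packing argument, at most $K=K(d)$ components come within distance one of a given cell. Adding particles in that cell therefore lowers $k$ by at most $K$.

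It follows that, given everything outside a cell, the cell is empty with probability at most $p=2^Ke^{-za^d}$. Any $j$ given cells are then all empty with probability at most $p^j$.

Let $\kappa=\lceil2/a\rceil+1$, and call a cell *bad* if it is within $\ell_\infty$-distance $\kappa$ in $\mathbb Z^d$ of an empty cell. Let $U$ be the unbounded nearest-neighbour component of the cells that are not bad.

No cell of $U$ is within distance $\kappa$ of a cell containing a blue particle. Otherwise we could walk from the blue particle to $U$, and then along $U$ to the outermost cells of $D$, using only nonempty cells. All of them would contain blue particles, which is impossible at the end of the walk.

Now suppose that the event in (10) occurs. The cells met by the polygonal line through the chain form a connected set disjoint from $U$. Let $H$ be the component of $\mathbb Z^d\setminus U$ containing them. Then $H$ is finite, and both $H$ and its complement are connected.

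For any such set, the cells of $H$ with a neighbour outside $H$ form a set that is connected when diagonal steps are allowed [DP96, Lemma 2.1; Tim13]. Here these cells are all bad, and they have the same bounding box as $H$. We have thus found a diagonally connected set of $j\ge r$ bad cells whose bounding box meets $Q$.

There are at most $C(d)^j$ such sets of size $j$. Each contains at least $j/(4\kappa+1)^d$ cells at mutual distances greater than $2\kappa$, and these require distinct empty cells. For small $p$, the probability in (10) is therefore at most
$$\sum_{j\ge r}C(d)^j\big((2\kappa+1)^dp\big)^{j/(4\kappa+1)^d}.$$
For large $z$ the $j$th term is at most $e^{-3j}$, which proves (10). ∎

## 6 The quantum model

In this section we apply Lemma 3.1 to paths. The role of Lemma 3.3 is played by an estimate showing that influence cannot concentrate at one point of a line.

### 6.1 A single line

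Given the other lines, a line $y=(y_0,\dots,y_N)$, with $y_0=0$ and $y_N=1$, has a law of the form
$$\pi_b(y)\propto\gamma^{J(y)}\exp\Big(\frac1N\sum_{r=1}^{N-1}b_ry_r\Big).$$
For line $i$, the field $b_r$ is the increment of $W$ in coordinate $i$ at $x^r$. By supermodularity it is increasing in the other lines.

For $\gamma\le1$ this is a ferromagnetic Ising chain. By the FKG inequality [FKG71], increasing functions are nonnegatively correlated under $\pi_b$, also after any spins are fixed. In particular $\pi_b$ increases stochastically with $b$, so line updates are monotone.

**Lemma 6.1.** *Suppose that $N\ge160R$, $0<\gamma\le R/N$ and $|b_r|\le4R$ for all $r$. Then:*

- *(a) $\pi_b(2^J)\le e^{7R}$;*
- *(b) for every increasing $\Psi$,*
$$\sum_r\operatorname{Cov}(\Psi,y_r)\ge\frac N{160R}\max_r\operatorname{Cov}(\Psi,y_r).$$

**Proof.** (a) The field factors of any two lines differ by a factor of at most $e^{4R}$, and the number of jumps is odd. Hence
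$$\pi_b(2^J)\le e^{4R}\,\frac{\sum_{j\text{ odd}}\binom Nj(2\gamma)^j}{N\gamma}\le e^{4R}\,\frac{\sinh(2N\gamma)}{N\gamma}\le2e^{6R}\le e^{7R}.$$

(b) Let $Z_r(s)$ be the total weight of positions $r,\dots,N$ when $y_r=s$. Fix $s\in\{0,1\}$ and put $v_r=Z_r(s)/(\gamma Z_r(1-s))\in[0,\infty]$. Then
$$\Pr[y_r\ne s\mid y_{r-1}=s]=\frac1{1+v_r},\qquad v_r\ge e^{-4R/N}\frac{v_{r+1}+1}{1+\gamma^2v_{r+1}} .$$
Let $w=N/(20R)\ge8$. The last expression is increasing in $v_{r+1}$. When $v_{r+1}\le w$ it is at least $v_{r+1}+\frac12$, because $(w+1)(4R/N+\gamma^2w)\le\frac12$. Therefore $v_r\ge\min\{w,(N-r)/2\}$, and at every position $r\le N-2w$ the conditional probability of a jump is at most $1/w$.

For $1\le r\le N/2$ and $0\le j\le w/4$ it follows that
$$c_j:=\Pr[y_{r+j}=1\mid y_r=1]-\Pr[y_{r+j}=1\mid y_r=0]\ge1-\frac{2j}w\ge\frac12 .$$
Conditioning on $y_r$ and using the FKG inequality gives
$$\operatorname{Cov}(\Psi,y_{r+j})=\mathbb E\operatorname{Cov}(\Psi,y_{r+j}\mid y_r)+c_j\operatorname{Cov}(\Psi,y_r)\ge\tfrac12\operatorname{Cov}(\Psi,y_r).$$
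All the covariances are nonnegative, so their sum is at least $(w/8)\operatorname{Cov}(\Psi,y_r)$. For $r>N/2$, run the same argument from right to left. ∎

### 6.2 Mixing and counting

**Proof of Theorem 2.5.** Put
$$u=nR,\qquad K=40u,\qquad k=\lceil N/T\rceil\le 2N/T,\qquad \delta=640R^2K/T\le1 .$$
Let $P_h$ and $\nu_h$ be the sweep and the path measure for $W(x)+h|x|$. We apply Lemma 3.1 to $P_{-\delta},P_0,P_\delta$, with $\mathcal G=\{J\le K\}$.

Define $(\sigma x)^r=x^{r-k}$ for $r<N$, where $x^s=\mathbf 0$ for $s\le0$, and keep $(\sigma x)^N=\mathbf 1$. Then $\sigma^T$ maps every path to the least path.

*Condition (i).* Since line updates are monotone, it suffices to check the condition for one update. The lines that are not updated agree on the two sides.

Take the conditional law of the updated line given $\sigma x$, and lower it by conditioning on zeros at positions $1,\dots,k$. Take its conditional law given $x$, raise it by conditioning on $y_{N-k}=1$, and apply $\sigma$. The two resulting laws are identical. This proves (i).

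*Condition (ii).* Let $x\in\mathcal G$ and $h\in\{-\delta,0\}$. The set $E$ of positions at which $x$ and $\sigma x$ differ has size at most $kK$. We couple the sweep $P_h$ from $x$ below the sweep $P_{h+\delta}$ from $\sigma x$, one line at a time.

Suppose that the lines already updated are ordered. Let $b+h+\delta$ be the field on the next line in the second sweep. By supermodularity, the field in the first sweep is at most $b+h+2R\mathbf 1_E$. Interpolate linearly from $b+h+2R\mathbf 1_E$ to $b+h+\delta$. All fields along the way are bounded by $4R$. By Lemma 6.1(b), the mean of an increasing $\Psi$ has derivative
$$\frac1N\sum_r\big(\delta-2R\mathbf 1_E(r)\big)\operatorname{Cov}(\Psi,y_r)\ge\Big(\frac\delta{160R}-\frac{2RkK}N\Big)\max_r\operatorname{Cov}(\Psi,y_r)\ge0 .$$
So the next lines can be coupled in order as well. This proves (ii).

*Condition (iii).* Applying Lemma 6.1(a) to each update shows that $\mathbb E\,2^J\le e^{7u}$ after a sweep from any state. We may therefore take $q=e^{7u}2^{-40u}$. By stationarity we also have
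$$\nu(2^J)\le e^{7u}. \tag{11}$$

*Mixing.* Let $\Phi(x)=(nN)^{-1}\sum_{r=1}^{N-1}|x^r|$. Then $\frac d{dh}\nu_h(\Phi)=n\operatorname{Var}_{\nu_h}\Phi\le n/4$. Couple the chain from any state above the chain from the least path. By Lemma 3.1, after $T+1$ sweeps their states $x\ge x'$ satisfy
$$\mathbb E[\Phi(x)-\Phi(x')]\le\frac{\delta n}2+2Tq .$$

Put $\zeta=\Phi(x)-\Phi(x')$, so that the paths differ at no more than $nN\zeta$ positions. In one further sweep, couple each update optimally. As long as the updated lines agree, the logarithm of the ratio of the next two line laws has oscillation at most $2Rn\zeta$. Their total variation distance is then at most $2Rn\zeta$. The chains therefore fail to meet with probability at most
$$2Rn^2\Big(\frac{\delta n}2+2Tq\Big)\le\frac{25600u^4}T+4u^2Te^{7u}2^{-40u}<0.04 .$$
This proves the mixing bound.

*Counting.* Normalize $W(\mathbf 0)=0$, so that $|W|\le u$. Let $Z(\gamma)$ be the sum of the weights (1). When $W=0$ it equals $\prod_i\frac12\big((1+\gamma_i)^N-(1-\gamma_i)^N\big)$.

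Pass from $0$ to $W$ through the supermodular functions $jW/\lceil u\rceil$. Each ratio of successive partition functions is the expectation of a variable in $[1/e,e]$. The mixing bound therefore lets us approximate $Z(\gamma)$ in time $\operatorname{poly}(n,R,N,1/\varepsilon)$.

It remains to compare $Z(\gamma)$ with $e^A(\mathbf 0,\mathbf 1)$. Expand $e^{A/N}(x,y)$ as a Dyson series over sequences of flips leading from $x$ to $y$. Along a sequence of $j$ flips, $W$ stays within $jR$ of $W(y)$. The entry therefore lies between the two numbers
$$e^{W(y)/N}\exp\Big(e^{\pm R/N}\sum_i\gamma_iX_i\Big)(x,y).$$
Using $e^{gX}=\cosh g\,(I+\tanh g\,X)$ and multiplying $N$ such matrices, we get
$$Z(e^{-2R/N}\gamma)\le e^A(\mathbf 0,\mathbf 1)\le e^{2nR^2/N}Z(e^{R/N}\gamma).$$
The function $s\mapsto\log Z(e^s\gamma)$ is convex and increasing. By (11) it grows by at most $7u$ on $[0,\log2]$, so its slope is at most $11u$ for $s\le R/N$. Hence
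$$\big|\log e^A(\mathbf 0,\mathbf 1)-\log Z(\gamma)\big|\le22nR^2/N .$$
Taking $N$ polynomially large completes the proof. ∎

### 6.3 The ground state energy

**Proof of Corollary 2.6.** (1) The diagonal part of a one-qubit term can be absorbed into $W$, which stays supermodular. Conjugating by a diagonal unitary on each qubit makes the off-diagonal part $\Gamma_iX_i$ with $\Gamma_i\ge0$.

Assume $\varepsilon\le1$. Raising each $\Gamma_i$ to at least $\varepsilon/(2n)$ changes $\lambda:=\lambda_{\max}(A)$ by at most $\varepsilon/2$. Normalize $W(\mathbf 0)=0$, so that $|\lambda|\le2nR$. Every entry of $e^A$ is then at least
$$c=e^{-nR}\big(\varepsilon/(2n)\big)^n.$$
For $\beta\ge2$, writing $e^{\beta A}=e^Ae^{(\beta-2)A}e^A$ gives
$$c^2e^{(\beta-2)\lambda}\le c^2\operatorname{tr}e^{(\beta-2)A}\le e^{\beta A}(\mathbf 0,\mathbf 1)\le e^{\beta\lambda}.$$
Thus $\beta^{-1}\log e^{\beta A}(\mathbf 0,\mathbf 1)$ is within $(4nR+2\log(1/c))/\beta$ of $\lambda$. Choose $\beta$ polynomially large and apply Theorem 2.5 to $\beta A$.

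(2) Let $A_0$ be the sum of the one-qubit terms, acting on the whole cube, and let $s$ be the sum of their norms. Let $\lambda$ be the largest eigenvalue of the restriction of $A_0$ to independent sets. For $U>2s$ put
$$A_U=A_0-U\sum_{vv'\text{ an edge}}x_vx_{v'} .$$
Complementing the bits on one side of the graph makes the penalty supermodular, so part 1 applies to $A_U$.

Clearly $\lambda_{\max}(A_U)\ge\lambda$. Conversely, suppose that a unit vector has norm $b$ outside the independent sets. Its Rayleigh quotient is at most
$$\lambda(1-b^2)+2sb+(s-U)b^2\le\lambda+2sb-(U-2s)b^2\le\lambda+\frac{s^2}{U-2s}.$$
A polynomially large $U$ therefore suffices.

(3) Since $F$ is not supermodular, some way of fixing all but two of its arguments gives $-cxy$ plus an affine function, with $c>0$. Large diagonal one-qubit terms fix those arguments, and further ones cancel the affine part. For any graph we can thus realize $\sum_vx_v-2\sum_{vv'}x_vx_{v'}$, where the second sum is over edges. Its maximum is the independence number. ∎
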